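\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[nameinlink,noabbrev]{cleveref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Et}{\widetilde{\mathbb E}}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ps}{\mathsf P_*}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks[2]

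\title{Optimal Cut Sparsifiers and the Parisi Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A cut sparsifier is a reweighted subgraph that preserves every cut up to
a factor $1\pm\eps$. We determine the leading constant in its worst-case
size. Every weighted graph on $n$ vertices has a cut sparsifier with
$(2\Ps^2+o(1))n/\eps^2$ edges as $\eps\to0$, and some graphs need this
many. Here $\Ps\approx0.7632$ is the ground-state energy of the
Sherrington--Kirkpatrick model, so $2\Ps^2\approx1.165$. The constant of
Batson, Spielman, and Srivastava is $4$, and spectral sparsification
cannot go below $2$. At average degree $d$, the optimal error is
$(2\Ps+o(1))/\sqrt d\approx1.526/\sqrt d$. This answers a question of
Chen, Shi, and Trevisan, who asked for error below $1.6/\sqrt d$ on
general graphs.

The upper bound is an existence result. We condition a Gaussian
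reweighting at an entropy cost of $O(n)$ and obtain a small-ball estimate
at the sharp radius. Projection and a minimax argument then turn an
independent edge sample into a sparsifier. The sampling probabilities
come from the gradient of a spin-glass ground-state energy, which we
bound for general variance profiles. The lower bound runs a local
algorithm on weighted trees. It uses the recent proof that the
zero-temperature Parisi measure has full support.
\end{abstract}

\section{Introduction and main results}

Cut sparsification shrinks a graph while retaining the weight of each of
its cuts. Bencz\'ur and Karger~\cite{bk} showed that
$O(n\log n/\eps^2)$ edges suffice. Batson, Spielman, and
Srivastava~\cite{bss} lowered this to $(4+o(1))n/\eps^2$ by preserving
the whole Laplacian quadratic form. The order $n/\eps^2$ is necessary
even for cuts~\cite{ackqwz,ckst}. What remains is the leading constant.

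It is convenient to allow $dn/2$ edges and ask for the smallest error.
The construction of~\cite{bss} gives $(2\sqrt2+o(1))/\sqrt d$. A
Ramanujan graph approximates the clique with error $(2+o(1))/\sqrt d$,
and Srivastava and Trevisan~\cite{st} showed that spectral sparsifiers of
general graphs cannot do better. Cuts are easier on the clique. Chen,
Shi, and Trevisan~\cite{cst} proved that a random regular graph preserves
its cuts with error $(2\sqrt{2/\pi}+o(1))/\sqrt d$, where
$2\sqrt{2/\pi}=1.595\ldots$. They asked whether every graph has a cut
sparsifier with error below $1.6/\sqrt d$, by a constructive or a
nonconstructive proof~\cite[Section~1.4]{cst}. They observed that no
approach was known for getting below $2/\sqrt d$.

We answer this question and find the optimal constant. It is expressed
through the Parisi constant
\[
 \Ps=\lim_{n\to\infty}n^{-3/2}\,
 \E\max_{\sigma\in\{\pm1\}^n}\sum_{u<v}g_{uv}\sigma_u\sigma_v
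 \approx0.7632,
\]
where the $g_{uv}$ are independent standard Gaussians.

\subsection{Main results}

\begin{theorem}[Arbitrary weighted inputs]\label{thm:main}
For every $\eta>0$ there is $\eps_0>0$ such that, for $0<\eps<\eps_0$,
every graph with $n$ vertices and nonnegative weights has an $\eps$-cut
sparsifier with at most $(2\Ps^2+\eta)n/\eps^2$ edges.
\end{theorem}

\begin{theorem}[Matching lower bound]\label{thm:lower}
For every $\eta>0$ there is $\eps_0>0$ such that, for $0<\eps<\eps_0$,
there are arbitrarily large unweighted regular graphs all of whose
$\eps$-cut sparsifiers have at least $(2\Ps^2-\eta)n/\eps^2$ edges.
\end{theorem}

The constant enters \cref{thm:main} through the following estimate. It
says that spreading a given total variance uniformly is asymptotically
the best way to make a ground-state energy large.

\begin{theorem}[Ground states with general variances]\label{thm:gs}
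For every $\eta>0$ there is $\tau>0$ with the following property. Let
$n\ge0$, let $0\le S_{uv}\le\tau$ and $f_v\ge0$, and put
\[
 X(\sigma)=\sum_{u<v}\sqrt{S_{uv}}\,g_{uv}\sigma_u\sigma_v
           +\sum_v\sqrt{f_v}\,g_v\sigma_v,
 \qquad V=\sum_{u<v}S_{uv}+\sum_vf_v,
\]
with independent standard Gaussian coefficients. Then
$\E\max_{\sigma\in\{\pm1\}^n}X(\sigma)\le(\Ps+\eta)(n/2+V)$.
\end{theorem}

The threshold $\eps_0$ in \cref{thm:main} depends on neither $n$ nor the
weights. We do not give a polynomial-time construction, since our proof
solves linear programs with one constraint per cut. \Cref{thm:lower}
uses a recent result on the support of the Parisi
measure~\cite{openai,chen}. The other two theorems do not use it.

\subsection{Consequences for cliques and spectral sparsifiers}

Solving $dn/2=2\Ps^2n/\eps^2$ gives the optimal worst-case error at
average degree $d$:
\[
 \eps=\frac{2\Ps+o_d(1)}{\sqrt d}\approx\frac{1.526}{\sqrt d}.
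\]
The comparison with $1.6$ needs no numerical evaluation, because
$\Ps\le\sqrt{2/\pi}$. The bound improves on~\cite{cst} even for the
clique. There it attains the value that Chen, Shi, and Trevisan predicted
for random regular graphs, although our sparsifier is a different graph.

Some graphs need $(2-o(1))n/\eps^2$ edges for spectral
approximation~\cite{st}. Thus the two notions have different worst-case
constants. The cut constant is at most a fraction $\Ps^2\approx0.58$ of
the spectral one.

\subsection{Related work}

Our proof has parallels with Anand's work on singular-value
sparsifiers~\cite{anand}, as we explain below. Reis and
Rothvoss~\cite{rr} constructed linear-size $\ell_1$ sparsifiers by
passing from a one-sided volume estimate to a two-sided one. Basu,
Kothari, Meka, and Tudose~\cite{bkmt} proved the one-sided estimate for
abelian Cayley graphs by a symmetry argument. On cuts, that symmetry is
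the gauge invariance of spin glasses~\cite{nishimori}. These works lose
constant factors. We use the same symmetry while tracking the mean of the
conditioned noise, and we symmetrize with the correlation inequality of
Nakamura and Tsuji~\cite{nt}.

Dembo, Montanari, and Sen~\cite{dms} showed that $\Ps$ governs the
extremal cuts of random regular graphs. El Alaoui, Montanari, and
Sellke~\cite{ems-local} attained this value by a local algorithm on
regular graphs of large girth, building on~\cite{montanari,ems}. Our
lower bound adapts their algorithm to irregular weighted graphs.

Guerra's bound~\cite{guerra} does not apply to \cref{thm:gs}, since the
matrix $S$ may be indefinite. Mourrat~\cite{mourrat} treated such models
with finitely many species by a comparison argument for Hamilton--Jacobi
equations. Chen, Issa, and Mourrat~\cite{cim} proved a concavity property
of the one-spin functional and reduced balanced models to a single
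species. We use both ideas. Since the number of species in our setting
can be $n$, we give a direct proof whose errors depend only on the
largest variance.

\subsection{Overview of the proof}

Independent sampling fails at any fixed constant, because a constant
fraction of the singleton cuts deviate too much. Anand~\cite{anand}
projects a Gaussian reweighting onto the degree equations of each piece
of the graph. This gives up few degrees of freedom compared with the
number of edges, but it lowers the variance that test vectors see. A
small-ball estimate follows, and projection and rounding produce the
sparsifier. Each piece is charged only for its own contribution, even
when pieces share vertices. Our proof has a similar outline. The matrix small-ball
theorem and partial coloring both lose constants, so we use other tools.

In place of the degree equations we use a nonlinear constraint that
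costs only $O(n)$ entropy. Give edge $e$ a Gaussian coupling $s_eg_e$,
let $\sigma^*$ be the ground state, and put
$\tilde g_{uv}=g_{uv}\sigma^*_u\sigma^*_v$. Every cut has nonnegative
weight under $s_e\tilde g_e$. The mean $a=\E\tilde g$ is the gradient of
the expected ground-state energy at $s$. We choose $s$ so that
$s_ea_e=\eps w_e$. The centered noise $s_e(\tilde g_e-a_e)$ then lowers
no cut by more than an $\eps$ fraction. Symmetrization shows that
unconditioned noise obeys both cut inequalities with probability
$e^{-O(n)}$.

Sampling edge $e$ with probability $w_e^2/s_e^2=a_e^2/\eps^2$ produces
noise of at most the same variance. \Cref{thm:gs} bounds the expected
number of sampled edges, since
\[
 \|a\|^2=\E\sum_{e=uv}a_eg_e\sigma^*_u\sigma^*_v
 \le(1+o(1))\Ps\sqrt{2n}\,\|a\|.
\]
A Lindeberg argument transfers the Gaussian estimate to the sample with
an additive error. A minimax argument removes that error by partly
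restoring a few edges. Additive errors are useful only within one weight
scale. We therefore split the graph into scales, and let heavier edges
hold together the vertices that the scales share.

\section{Cut approximation and the Parisi constant}

Graphs are finite and simple. For $\sigma\in\{\pm1\}^n$, let
$\chi^\sigma$ be the indicator vector of the pairs $uv$ with
$\sigma_u\ne\sigma_v$. For a real edge vector $y$, write
$y[\sigma]=\langle y,\chi^\sigma\rangle$. The symbol $\odot$ denotes the
coordinatewise product, and $C$ denotes an absolute constant that may
change between occurrences.

\begin{definition}[Cut sparsifier]
A vector $\tilde w\ge0$ with $\supp\tilde w\subseteq\supp w$ is an
$\eps$-cut sparsifier of $w\ge0$ if
$|(\tilde w-w)[\sigma]|\le\eps w[\sigma]$ for all $\sigma$.
\end{definition}

For a nondecreasing integrable function $\zeta:[0,1)\to[0,\infty)$, let
$\Phi_\zeta$ solve
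$\partial_t\Phi+\frac12(\partial_x^2\Phi+\zeta(t)(\partial_x\Phi)^2)=0$
with $\Phi(1,x)=|x|$. The Parisi formula~\cite{talagrand,ac} states that
\begin{equation}\label{eq:parisi}
 \Ps=\inf_\zeta\mathsf P(\zeta),\qquad
 \mathsf P(\zeta)=\Phi_\zeta(0,0)-\frac12\int_0^1t\zeta(t)\,dt.
\end{equation}
The functional $\mathsf P$ is Lipschitz in $L^1$. If $\zeta$ equals $c>0$
on $[s,t)$, then
$\Phi_\zeta(s,x)=c^{-1}\log\E\exp(c\,\Phi_\zeta(t,x+\sqrt{t-s}\,g))$.
Taking $\zeta=0$ gives $\Ps\le\sqrt{2/\pi}$.

Let $L$ be the Laplacian of $w$, and let $R_e$ be the effective resistance
of $e$. The next statement follows from the row-selection theorem of
Cohen, Nelson, and Woodruff~\cite{cnw}, applied to the rows
$\sqrt{y_{uv}}\,L^{\dagger/2}(e_u-e_v)$. The case $y=w$, $k=n$ is the
theorem of~\cite{bss}.

\begin{theorem}[Sparsifying a subgraph]\label{thm:cnw}
Let $0\le y\le w$, $0<\delta\le1/2$, and $k\ge\max\{1,\sum_ey_eR_e\}$.
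There is $\tilde y\ge0$, supported on at most $Ck/\delta^2$ edges of
$\supp y$, with $|(\tilde y-y)[\sigma]|\le\delta w[\sigma]$ for all
$\sigma$.
\end{theorem}

Write $\gamma$ for standard Gaussian measure and $g$ for a sample from it.

\begin{theorem}[Nakamura and Tsuji~\cite{nt}]\label{thm:nt}
If $K_1,K_2\subseteq\R^m$ are convex, have nonempty interior, and satisfy
$\int_{K_i}z\,d\gamma(z)=0$, then
$\gamma(K_1\cap K_2)\ge\gamma(K_1)\gamma(K_2)$.
\end{theorem}

We also use two standard consequences of Gaussian concentration. For an
$L_0$-Lipschitz function $Y$, a probability measure $\mu$, and a closed
set $K$,
\begin{equation}\label{eq:conc}
 \E_\mu Y\le\E Y(g)+L_0\sqrt{2\KL(\mu\|\gamma)},\qquad
 \E\dist(g,K)^2\le1+2\log\frac1{\gamma(K)}.
\end{equation}
If $\xi$ is a finite-valued function of $g$, the law of $g$ given $\xi=i$
has relative entropy $\log(1/\Pr[\xi=i])$. Its average over $i$ is the
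Shannon entropy $\Ent(\xi)$.

\section{Ground states with general variances}

This section proves \cref{thm:gs}. Extend $S$ to a symmetric matrix with
zero diagonal, and let $S_v=\sum_uS_{uv}$, so that $\sum_vS_v\le2V$.
Fix $\Delta>0$ and $K\ge3$. Set $\zeta_k=k\Delta$ and $\beta=\zeta_{K+1}$.
For $x\in(0,\infty)^{n\times K}$, let $y_1,\ldots,y_K$ be centered
Gaussian vectors, independent of each other and of $X$, where $y_k$ has
covariance $\diag(x_{\cdot,k})$. For $t\in[0,1]$, define
\[
 \Phi_K=\frac1\beta\log\sum_\sigma
 e^{\beta(\sqrt tX(\sigma)+\langle y_1+\cdots+y_K,\sigma\rangle)},
 \qquad
 \Phi_{k-1}=\frac1{\zeta_k}\log\E_k\,e^{\zeta_k\Phi_k}.
\]
Here $\E_k$ integrates $y_k$, and $\E_1$ also integrates $X$. Put
$F(t,x)=\Phi_0$. Jensen's inequality gives $F(1,x)\ge\E\max X$. At $t=0$
the spins decouple, so $F(0,x)=\sum_v\psi(x_{v,\cdot})$ for a function
$\psi$ of $K$ variables.

Let $\Et$ denote expectation after tilting the Gaussians by
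$\prod_ke^{\zeta_k(\Phi_k-\Phi_{k-1})}$ and drawing $\sigma$ from the
Gibbs measure in $\Phi_K$. Conditional covariances in this section refer
to this law. For $1\le k\le K$, let $\cF_k$ be generated by
$X,y_1,\ldots,y_k$, and write
\[
 M_k=\Et[\sigma\mid\cF_k],\qquad p_{v,k}=\Et M_{k,v}^2,\qquad
 p_{uv,k}=\Et\bigl(\Et[\sigma_u\sigma_v\mid\cF_k]\bigr)^2.
\]
The numbers $p_{v,k}\in[0,1]$ are nondecreasing in $k$.

\begin{lemma}[Derivatives]\label{lem:deriv}
As a function of $y_1+\cdots+y_k$, the quantity $\Phi_k$ has gradient
$M_k$ and Hessian at least $\zeta_k\Cov(\sigma\mid\cF_k)$. Moreover,
\begin{align}
 \partial_{x_{v,k}}F&=\tfrac12\Bigl(\beta-\Delta\sum_{j=k}^Kp_{v,j}\Bigr)
 \in[0,\beta/2],\label{eq:dx}\\
 \partial_tF&=\tfrac12\sum_{u<v}S_{uv}\Bigl(\beta-\Delta\sum_{j=1}^Kp_{uv,j}\Bigr)
 +\tfrac12\sum_vf_v\Bigl(\beta-\Delta\sum_{j=1}^Kp_{v,j}\Bigr).\label{eq:dt}
\end{align}
\end{lemma}
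\begin{proof}
Suppose a Gaussian $y$ integrated at level $k$ multiplies a function
$\phi(\sigma)$. Let $m_j=\Et[\phi\mid\cF_j]$ and $m_{K+1}=\phi$.
Differentiating the recursion gives
\[
 \partial_y\Phi_k=m_k,\qquad
 \partial_y^2\Phi_k=\sum_{j=k+1}^{K+1}\zeta_j\,
 \Et[(m_j-m_{j-1})^2\mid\cF_k].
\]
Taking $\phi$ linear proves the first assertions. By the heat equation,
the derivative of $F$ in the variance of $y$ is
$\frac12\Et[\partial_y^2\Phi_k+\zeta_km_k^2]$. If $\phi^2=1$, summation
by parts turns this into $\frac12(\beta-\Delta\sum_{j=k}^K\Et m_j^2)$.
Apply this with $\phi=\sigma_v$ and $\phi=\sigma_u\sigma_v$.
\end{proof}

The next property is due to Chen, Issa, and Mourrat~\cite{cim}. We
include a proof, which uses monotonicity as in Panchenko~\cite{panchenko}.

\begin{lemma}[Concavity for one spin]\label{lem:concave}
The function $\psi$ is concave on $(0,\infty)^K$.
\end{lemma}
\begin{proof}
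Take $n=1$ and $t=0$, and use the coordinates $q_j=x_1+\cdots+x_j$. By
\eqref{eq:dx}, the Hessian of $\psi$ is $-\Delta/2$ times the matrix
$(\partial p_j/\partial q_l)$, which is therefore symmetric. We show that
its off-diagonal entries are nonpositive and its row sums are
nonnegative. Diagonal dominance then finishes the proof.

Let $\mathcal I$ be the class of even functions that are nondecreasing on
$[0,\infty)$. Each $\Phi_k$ is even and convex, so
$(\Phi_k')^2\in\mathcal I$. Let $P_k(h,dy)$ be the Markov kernel with
density proportional to $e^{\zeta_k\Phi_k(y)-(y-h)^2/2x_k}$. Then
$p_j=P_1\cdots P_j(\Phi_j')^2(0)$. Under $P_k(h,\cdot)$, the law of $|y|$
depends on $h$ through the factor $\cosh(hy/x_k)$. It increases in
likelihood ratio with $|h|$, so $P_k$ preserves $\mathcal I$. Any two
functions in $\mathcal I$ have nonnegative covariance under any law.

Fix $j<l$. The heat equation gives, for every $i<l$,
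\[
 \partial_{q_l}\Phi_i=-\tfrac\Delta2P_{i+1}\cdots P_l(\Phi_l')^2
 +\text{constant},
\]
so $-\partial_{q_l}\Phi_i\in\mathcal I$. Hence
$\partial_{q_l}(\Phi_j')^2\le0$. For $i\le j$ and fixed
$\phi\in\mathcal I$, we also have
$\partial_{q_l}(P_i\phi)=\zeta_i\Cov_{P_i}(\phi,\partial_{q_l}\Phi_i)\le0$.
Thus $\partial p_j/\partial q_l\le0$.

The sum of row $j$ is $\partial p_j/\partial x_1$. Only $P_1$ depends on
$x_1$, and the law of $|y|$ under $P_1(0,\cdot)$ increases in likelihood
ratio with $x_1$. So this sum is nonnegative.
\end{proof}

Following~\cite{mourrat}, we compare $F$ with an affine function at a
point of contact. At such a point, the edge terms in \eqref{eq:dt}
nearly factor.

\begin{lemma}[Factorization at a maximizer]\label{lem:factor}
Let $0<\kappa\le\beta/2$ and $\lambda\in[0,\beta/2]^K$. Fix $t$, and
suppose $x$ maximizes
\begin{equation}\label{eq:contact}
 F(t,x)-\sum_{v,k}\lambda_kx_{v,k}+\kappa\sum_{v,k}(\log x_{v,k}-x_{v,k}).
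\end{equation}
Then $\partial_{x_{v,k}}F\le\lambda_k+\kappa$ for all $v,k$. If
$\sqrt\tau\le\kappa/(2\beta)$, then
\[
 \Delta\sum_{j=1}^K\sum_{u<v}S_{uv}\,p_{uv,j}
 \ge\Delta\sum_{j=1}^K\sum_{u<v}S_{uv}\,p_{u,j}p_{v,j}
 -6\Delta V-C_1\sqrt\tau\,(n+V),
\]
where $C_1$ depends only on $\Delta,K,\kappa$.
\end{lemma}
\begin{proof}
Stationarity reads $\partial_{x_{v,k}}F=\lambda_k+\kappa-\kappa/x_{v,k}$.
This proves the first claim and gives $x_{v,k}\ge\kappa/\beta$. Fix
$1\le l\le K-2$. Put $Z_v=M_{l,v}^2$ and
$I_l=\sum_vS_v(p_{v,l+1}-p_{v,l})$. We let $C_1$ change from line to line.

\paragraph{Conditional covariances.}
Given $\cF_l$, the vector $y_{l+1}$ has density $e^{-U}$, where
\[
 U(y)=\tfrac12\sum_vy_v^2/x_{v,l+1}-\zeta_{l+1}\Phi_{l+1}+\text{constant}.
\]
Integration by parts shows that $\nabla^2U$ and $\nabla U\nabla U^\top$
have the same mean. By \cref{lem:deriv},
\[
 B:=\Et[\Cov(\sigma\mid\cF_{l+1})\mid\cF_l]
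 \preceq\frac\beta{\kappa\Delta^2}I.
\]
This is the covariance bound familiar from stochastic
localization~\cite{em}. Write $\Cov(\sigma\mid\cF_l)=A+B$ with
$A=\Cov(M_{l+1}\mid\cF_l)$. We have $2|A_{uv}|\le A_{uu}+A_{vv}$ and
$\Et A_{vv}=p_{v,l+1}-p_{v,l}$. Also
$\sum_{u,v}S_{uv}|B_{uv}|\le\|S\|_F\|B\|_F\le C_1\sqrt{\tau Vn}$.
Since $p_{uv,l}\ge\Et Z_uZ_v-2\Et|A_{uv}+B_{uv}|$, we obtain
\begin{equation}\label{eq:step1}
 \sum_{u<v}S_{uv}p_{uv,l}
 \ge\sum_{u<v}S_{uv}\Et Z_uZ_v-I_l-C_1\sqrt\tau\,(n+V).
\end{equation}

\paragraph{Moving variance between levels.}
Let $0\le\delta_v\le\kappa/(2\beta)$. Form $x'$ by moving variance
$\delta_v$ from level $l+1$ to level $l+2$ at each vertex. For
$y\sim\mathcal N(0,\diag\delta)$, a Lipschitz function $\phi$, and a
vector $m$, a change of mean and H\"older's inequality give
\[
 \frac1{\zeta_{l+2}}\log\E e^{\zeta_{l+2}\phi(y)}
 \ge\frac1{\zeta_{l+1}}\log\E e^{\zeta_{l+1}\phi(y+\Delta\delta\odot m)}
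 -\frac\Delta2\sum_v\delta_vm_v^2.
\]
Apply this to the moved variance. Writing $\Phi_l^{\rm new}$ for the
recursion at $x'$ and $h=y_1+\cdots+y_l$, we get
\[
 \Phi_l^{\rm new}(h)\ge\Phi_l(h+\Delta\delta\odot m)
 -\frac\Delta2\sum_v\delta_vm_v^2.
\]
Take $m=M_l$. Convexity of $\Phi_l$ gives
$\Phi_l^{\rm new}\ge\Phi_l+\frac\Delta2\langle\delta,Z\rangle$. Every
remaining exponent $\zeta_k$ is at least $\Delta$, so Jensen's inequality
yields
\[
 F(t,x')-F(t,x)\ge\Delta^{-1}\log\Et\,e^{\Delta^2\langle\delta,Z\rangle/2}.
\]
On the other hand, maximality and the bound $a-\log(1+a)\le a^2$ for
$a\ge-1/2$ give
\[
 F(t,x')-F(t,x)\le\langle\nabla_xF,x'-x\rangle+C_1\|\delta\|^2
 =\tfrac\Delta2\langle\delta,p_{\cdot,l+1}\rangle+C_1\|\delta\|^2.
\]
Combining these bounds with $\E Y_+\le\log(1+\E e^Y)$ shows that
$\Et\langle\delta,Z-p_{\cdot,l+1}\rangle_+\le C_1(1+\|\delta\|^2)$.

\paragraph{Local averages.}
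Fix $v$ and take $\delta_u=S_{uv}/\sqrt\tau$, so that
$\|\delta\|^2\le S_v$. For $D_v=(S(p_{\cdot,l+1}-Z))_v$, the last bound
says $\Et(-D_v)_+\le C_1\sqrt\tau(1+S_v)$. Since $\sum_v\Et D_v=I_l$, it
follows that $\sum_v\Et(D_v)_+\le I_l+C_1\sqrt\tau(n+V)$. Now
$Z_v(SZ)_v\ge Z_v(Sp_{\cdot,l})_v-(D_v)_+$, and hence
\[
 \sum_{u<v}S_{uv}\Et Z_uZ_v
 \ge\sum_{u<v}S_{uv}p_{u,l}p_{v,l}-I_l-C_1\sqrt\tau\,(n+V).
\]
Insert this in \eqref{eq:step1} and sum over $l$, using
$\sum_lI_l\le2V$. The two omitted levels lose at most $V$ each.
\end{proof}

\begin{proof}[Proof of \cref{thm:gs}]
By \eqref{eq:parisi} and Lipschitz continuity, we can choose
$\Delta\le\eta$, $\beta\ge1/\eta$, and $0=q_0<\cdots<q_K=1$ such that the
function $\zeta$ equal to $\zeta_k$ on $[q_{k-1},q_k)$ has
$\mathsf P(\zeta)\le\Ps+\eta$. Let $x^*_k=q_k-q_{k-1}$, and let $p^*_j$ be
the one-spin values at $x^*$. Put
\[
 \lambda=\nabla\psi(x^*),\qquad
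 B_0=\psi(x^*)-\langle\lambda,x^*\rangle,\qquad
 A_0=\tfrac12\Bigl(\beta-\Delta\sum_j(p^*_j)^2\Bigr).
\]
\Cref{lem:concave} gives $\psi(x)-\langle\lambda,x\rangle\le B_0$ for all
$x$. Letting $x\to0$ shows that $B_0>0$, and clearly $A_0>0$. By
\eqref{eq:dx},
\begin{align}
 B_0+\frac{A_0}2
 &=\psi(x^*)-\frac\beta4+\frac\Delta4\sum_j\bigl(2p^*_jq_j-(p^*_j)^2\bigr)\notag\\
 &\le\psi(x^*)-\frac14\Bigl(\beta-\Delta\sum_jq_j^2\Bigr)
 =\psi(x^*)-\frac12\int_0^1t\zeta(t)\,dt
 \le\Ps+2\eta.\label{eq:AB}
\end{align}
The last step uses $\beta^{-1}\log(2\cosh\beta h)\le|h|+\beta^{-1}\log2$.

Take $\kappa$ and $\tau$ as in \cref{lem:factor}, and let
$\Theta>(A_0+2\kappa+3\Delta)V+C_1\sqrt\tau(n+V)$. Subtract $t\Theta$
from \eqref{eq:contact} and maximize over both $t$ and $x$. A maximizer
exists because $F(t,x)\le F(0,x)+\beta V/2$ and the last term of
\eqref{eq:contact} is coercive. At the maximizer, \cref{lem:factor} and
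\eqref{eq:dx} give
\[
 \Delta\sum_{j\ge k}(p_{v,j}-p^*_j)\ge-2\kappa
 \qquad\text{for all }v,k.
\]
By summation by parts, the same lower bound holds after weighting the
terms by any nondecreasing sequence in $[0,1]$. Using the weights
$p_{u,j}$ and then $p^*_j$ gives
$\Delta\sum_jp_{u,j}p_{v,j}\ge\Delta\sum_j(p^*_j)^2-4\kappa$. Likewise,
$\Delta\sum_jp_{v,j}\ge\Delta\sum_j(p_j^*)^2-2\kappa$. If $t>0$, then
\eqref{eq:dt} and \cref{lem:factor} give $\partial_tF<\Theta$, which
contradicts maximality. Thus $t=0$, and the maximum is at most $nB_0$.

Compare with the point where $t=1$ and every $x_{v,k}=\kappa$. We get
\[
 \E\max X\le nB_0+\Theta+nK\kappa\bigl(\beta+\log(1/\kappa)\bigr).
\]
Choose $\kappa$ small, and then $\tau$ small. By \eqref{eq:AB}, there are
constants $A,B>0$, depending only on $\eta$, with
$\E\max X\le nB+VA$ and $B+A/2\le\Ps+C\eta$. Apply this to $X/c$, where
$c=\sqrt{A/(2B)}$. Whenever all $S_{uv}\le c^2\tau$, we obtain
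\[
 \E\max X\le\sqrt{2AB}\,(n/2+V)\le(\Ps+C\eta)(n/2+V).
\]
Rescaling $\eta$ completes the proof.
\end{proof}

\section{From a one-sided constraint to a small-ball estimate}

A large convex set need not meet its reflection. The next lemma shows
that the intersection is large if the set carries a centered measure of
small relative entropy. The set is not dilated.

\begin{lemma}[Symmetrization]\label{lem:symm}
Let $K\subseteq\R^m$ be closed and convex. Suppose a probability measure
$\mu$ on $K$ has mean zero and $\KL(\mu\|\gamma)\le h$. Then
$\gamma(K\cap-K)\ge e^{-C(1+h)}$.
\end{lemma}
\begin{proof}
Since $\mu$ has a density and mean zero, the origin is interior to $K$.
Hence $Z(a)=\int_Ke^{\langle a,z\rangle}d\gamma(z)$ is coercive and has a
minimizer $a$. The probability measure $\mu'$ on $K$ with
$\gamma$-density $e^{\langle a,z\rangle}/Z(a)$ is log-concave and has
mean zero. The Gibbs variational principle gives
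$\KL(\mu'\|\gamma)=-\log Z(a)\le h$. By Gr\"unbaum's
inequality~\cite{grunbaum} for log-concave measures, every half-space $J$
containing the origin has $\mu'(J)\ge1/e$. The entropy inequality
$\mu'(A)\log(1/\gamma(A))\le h+\log2$ then gives
\begin{equation}\label{eq:half}
 \gamma(K\cap J)\ge e^{-e(h+\log2)}.
\end{equation}

Let $G(u)=\Pr[|g_1|\le u]$ and $\mathcal G(u)=\int_{-\infty}^uG$. The
function $c\mapsto\int_K\mathcal G(1+\langle c,z\rangle)\,d\gamma(z)$ is
also coercive. For a minimizer $c$, define the convex set
\[
 K'=\{(z,u)\in K\times\R:\ |u|\le1+\langle c,z\rangle\}.
\]
Stationarity says that $\int_Kz\,G(1+\langle c,z\rangle)\,d\gamma=0$.
Together with symmetry in $u$, this shows that $K'$ has Gaussian
barycenter zero. By \eqref{eq:half},
$\gamma(K')\ge G(1)e^{-e(h+\log2)}$. Apply \cref{thm:nt} to $K'$ and
$-K'$. Their intersection lies in $(K\cap-K)\times\R$.
\end{proof}

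\section{Repairing additive errors}

An additive guarantee gives no control of small cuts. We can make it
multiplicative by shrinking the perturbation on edges of small total
weight. The proof uses the fact that cuts are closed under symmetric
difference.

\begin{lemma}[Repair]\label{lem:repair}
Let $\delta\in\R^E$, let $w\in\R^E$ be positive, and let $c$ assign
nonnegative weights to pairs of vertices. Suppose
$|\delta[\sigma]|\le c[\sigma]+D$ for all $\sigma$. For every $\lambda>0$
there is $\theta\in[0,1]^E$ with
\[
 \sum_ew_e(1-\theta_e)\le\frac{2D}\lambda,\qquad
 |(\theta\odot\delta)[\sigma]|\le(c+\lambda w)[\sigma]
 \quad\text{for all }\sigma.
\]
\end{lemma}
\begin{proof}
We may assume $D>0$. The vectors $\theta\in[0,1]^E$ satisfying the first
inequality form a compact convex set. By the minimax theorem, it suffices
to treat one nonnegative combination of the other constraints at a time.
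So let $z^\pm=\sum_\sigma\alpha^\pm_\sigma\chi^\sigma$ with
$\alpha^\pm\ge0$. We need $\theta$ in that set with
\begin{equation}\label{eq:dual}
 \langle\theta\odot\delta,z^+-z^-\rangle
 \le\langle c+\lambda w,z^++z^-\rangle.
\end{equation}
Put $Z=\langle w,z^++z^-\rangle$. If $Z=0$, take $\theta\equiv1$.
Otherwise let $L_0=\lambda Z/(2D)$ and
$\phi(z)=L_0(1-e^{-2z/L_0})/2\le z$.

For each sign, take an independent Poisson number of copies of every
$\sigma$, with mean $\alpha_\sigma^\pm/L_0$, and multiply all the copies
coordinatewise. The product separates a pair $e$ with probability
$\phi(z^\pm_e)/L_0$. Averaging the hypothesis gives
$|\langle\delta,\phi(z^\pm)\rangle|\le\langle c,z^\pm\rangle+L_0D$.

Let $\theta_e$ be the average of $\phi'$ between $z_e^-$ and $z_e^+$.
Then $\theta\odot(z^+-z^-)=\phi(z^+)-\phi(z^-)$. Since $2L_0D=\lambda Z$,
this proves \eqref{eq:dual}. Finally, $0\le1-\phi'(z)\le2z/L_0$ gives
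$\sum_ew_e(1-\theta_e)\le Z/L_0=2D/\lambda$.
\end{proof}

\section{Sparsifying one scale}

In this section and the next, $\eta>0$ is small and fixed, and $\eps$ is
sufficiently small in terms of $\eta$. The notation $o(1)$ refers to
$\eps\to0$, at a rate depending only on $\eta$. Set
\[
 N=\lceil\eta^{-3}\rceil,\qquad\Lambda=\eps^{-1/24},\qquad
 Q=\Lambda^{1/N},\qquad\omega=\eps^{11/12}.
\]

\begin{definition}[Piece]
A piece of height $H$ is a nonempty graph with edge set $E$, no isolated
vertices, positive weights $w_e$, and scales $h_e\in[H/\Lambda,H]$. Its
vertices are partitioned into blocks, and each block into clusters. Every
edge joins two different clusters of one block. The vertices of each
cluster are arranged along an auxiliary path. The vector $b$ gives every
path edge the weight $b_0=\eta\eps QH/2$.
\end{definition}

The paths will stand for heavier parts of the input graph. Call a cluster
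large if it has more than $\eps^{-1/2}$ vertices, and small otherwise.
Let $r$ be the number of clusters minus the number of blocks, and put
\[
 \ell=\sum_{\text{blocks}}(\#\text{large clusters}-1)_+,\qquad
 W=\sum_e\frac{w_e}{h_e},\qquad \nu=r+W+\eps^3|E|\ge1.
\]
Note that $\sum_ew_e\le HW$, and that there are fewer than $2|E|$ path
edges. The root of a cluster is the first vertex of its path. In each
block we pin one cluster, choosing a large one if possible. Flipping a
whole block changes neither $w[\sigma]$ nor $b[\sigma]$. We therefore
restrict to signings with value $+1$ at the pinned roots. These form a
group. Each is determined by $r$ root signs and the set of path edges
that it cuts.

\subsection{Choosing the variances}

For $s\in(0,\infty)^E$, define
\[
 \Gamma(s)=\E\max_\sigma\Bigl(\sum_{e=uv}s_eg_e\sigma_u\sigma_v-2b[\sigma]\Bigr)\ge0.
\]
Let $\sigma^*$ be the maximizer, with ties broken by a fixed order, and
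put $\tilde g_e=g_e\sigma^*_u\sigma^*_v$. Almost surely all maximizers
cut the same edges of $E$. Hence $\Gamma$ is differentiable, with
gradient $a=\E\tilde g$. Fix $s$ maximizing
\[
 \sum_e\eps w_e\log s_e-\Gamma(s)
 \qquad\text{subject to}\qquad 0<s_e^2\le\eps^2w_eh_e/\eta.
\]
The maximum is attained, since the objective tends to $-\infty$ when any
$s_e\to0$. The optimality conditions give
\begin{equation}\label{eq:kkt}
 s_ea_e\le\eps w_e,\quad\text{with equality unless }s_e^2=\eps^2w_eh_e/\eta.
\end{equation}
We will sample edge $e$ with probability $p_e=\min\{1,w_e^2/s_e^2\}$.

\begin{lemma}[Entropy of the ground state]\label{lem:entropy}
The set of path edges cut by $\sigma^*$ has entropy $o(\nu)$.
Consequently, $\Ent(\sigma^*)\le2\nu$.
\end{lemma}
\begin{proof}
Comparison with the constant signing gives
$2\E b[\sigma^*]\le\sum_es_ea_e\le\eps HW$. Thus the expected number of
cut path edges is at most $W/(\eta Q)$. A Bernoulli variable of mean $p$
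has entropy at most $p\,t+e^{-t}$ for every $t>0$. Take
$t=4\log(1/\eps)$ and sum over the path edges. The result is at most
$4W\log(1/\eps)/(\eta Q)+2\eps^4|E|=o(\nu)$. The root signs add at most
$r\log2$.
\end{proof}

\begin{lemma}[Expected sample size]\label{lem:count}
We have $\eps^2\sum_ep_e\le2\Ps^2r+C\eta\nu+C\ell/\eta$.
\end{lemma}
\begin{proof}
Let $\bar a_e=\min\{(a_e)_+,\eps\}$ and $A=\|\bar a\|^2$. By
\eqref{eq:kkt}, $\eps^2\sum_ep_e\le A+\eta W$. Also
\[
 A\le\langle\bar a,a\rangle=\E\sum_{e=uv}\bar a_eg_e\sigma_u^*\sigma_v^*.
\]
Let $\xi$ record the path edges cut by $\sigma^*$ and its signs at the
$\ell$ unpinned large roots. Then $\Ent(\xi)\le\ell+o(\nu)$. For each
possible value $i$ of $\xi$, let $Y_i(g)$ be the maximum of
$\sum_{e=uv}\bar a_eg_e\sigma_u\sigma_v$ over the signings consistent
with $i$. This function is $\sqrt A$-Lipschitz.

For fixed $i$, the free variables are the root signs of at most $r$ small
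clusters. Two small clusters are joined by at most $1/\eps$ edges, so
their total coupling has variance at most $\eps$. Edges to the other
clusters give Gaussian fields, and the remaining edges give a constant
of mean zero. Divide the Hamiltonian by $2\Ps$ and apply \cref{thm:gs}.
This gives $\E Y_i\le(1+C\eta)(\Ps^2r+A/2)$.

As in Russo and Zou~\cite{rz}, we apply \eqref{eq:conc} conditionally on
$\xi$:
\[
 A\le\E Y_\xi\le(1+C\eta)\Bigl(\Ps^2r+\frac A2\Bigr)+\sqrt{2A\Ent(\xi)}.
\]
The last term is at most $\eta A+\Ent(\xi)/\eta$. Solving for $A$ gives
$A\le(2\Ps^2+C\eta)r+C\Ent(\xi)/\eta$, which proves the lemma.
\end{proof}

\begin{lemma}[Small ball for cuts]\label{lem:smallball}
The set
\[
 \mathcal K=\{z\in\R^E:\ |(s\odot z)[\sigma]|\le(\eps w+b)[\sigma]
 \text{ for all }\sigma\}
\]
satisfies $\gamma(\mathcal K)\ge e^{-C\nu}$.
\end{lemma}
\begin{proof}
Compare $\sigma^*$ with $\sigma^*\odot\sigma$. Optimality gives
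\[
 (s\odot\tilde g)[\sigma]\ge b[\sigma^*]-b[\sigma^*\odot\sigma]\ge-b[\sigma].
\]
By \eqref{eq:kkt}, the centered vector $\tilde g-a$ therefore lies in
\[
 K=\{z:\ (s\odot z)[\sigma]\ge-(\eps w+b)[\sigma]\text{ for all }\sigma\}.
\]
Given $\sigma^*$, the map $g\mapsto\tilde g$ is a fixed change of signs,
which preserves $\gamma$. By convexity of relative entropy, the law of
$\tilde g$ has relative entropy at most $\Ent(\sigma^*)\le2\nu$.
Subtracting the mean lowers this by $\|a\|^2/2$. Since
$\mathcal K=K\cap-K$, \cref{lem:symm} applies.
\end{proof}

\subsection{From Gaussian noise to an edge sample}

Let $\xi_e$ be independent Bernoulli variables with means $p_e$, and set
$\delta_e=(1-\omega)w_e(\xi_e/p_e-1)$. The choice of $p_e$ and the cap on
$s_e$ give
\begin{equation}\label{eq:noise}
 \E\delta_e=0,\qquad\E\delta_e^2\le s_e^2,\qquad
 |\delta_e|\le\frac{\eps^2H}\eta,\qquad
 \sum_es_e^2\le\frac{\eps^2H^2W}\eta.
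\end{equation}
We hold back an $\omega$ fraction of every weight so that there is room
for a correction.

\begin{lemma}[Additive guarantee]\label{lem:additive}
There are a random vector $\rho$ with $|\rho_e|\le\omega w_e$ and a
random variable $D\ge0$ with $\E D\le C\eta^{-2}\eps^{13/12}H\nu$ such that
\[
 |(\delta-\rho)[\sigma]|\le(\eps w+2b)[\sigma]+D
 \qquad\text{for all }\sigma.
\]
\end{lemma}
\begin{proof}
For $j\in\{1,2\}$, $y\in\R^E$, and $\pi^\pm$ in the convex hull of the
cut vectors, define
\[
 J_j(y;\pi^+,\pi^-)=\langle y,\pi^+-\pi^-\rangle
 -\langle\eps w+jb,\pi^++\pi^-\rangle
 -\omega\sum_ew_e|\pi^+_e-\pi^-_e|.
\]
Let $D_j(y)$ be its maximum over $\pi^\pm$. By the minimax theorem,
\[
 D_2(y)=\min_{|\rho_e|\le\omega w_e}\Bigl(
 \max_\sigma(y-\rho-\eps w-2b)[\sigma]
 +\max_\sigma(\rho-y-\eps w-2b)[\sigma]\Bigr).
\]
Both maxima are nonnegative. It therefore suffices to bound
$D=D_2(\delta)$ in expectation.

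\paragraph{Gaussian noise.}
Let $z$ be the Euclidean projection of $g$ onto $\mathcal K$. Using
$|\pi^+_e-\pi^-_e|\le1$, we get
\[
 D_1(s\odot g)\le\sum_e\bigl(s_e|g_e-z_e|-\omega w_e\bigr)_+
 \le\sum_e\frac{s_e^2(g_e-z_e)^2}{4\omega w_e}
 \le\frac{\eps^2H}{4\eta\omega}\|g-z\|^2.
\]
\Cref{lem:smallball} and \eqref{eq:conc} give $\E\|g-z\|^2\le C\nu$. Let
$\delta^G$ have independent centered Gaussian coordinates with the same
variances as $\delta$. Since $D_1$ is convex and these variances are at
most $s_e^2$,
\[
 \E D_1(\delta^G)\le\E D_1(s\odot g)\le C\eta^{-1}\eps^{13/12}H\nu.
\]

\paragraph{Discretization.}
Set $k=\lceil\eps^{-1/3}\rceil$ and $\beta=\eps^{-17/12}/H$. Define
$\Psi(y)=\beta^{-1}\log\sum e^{\beta J_2(y;\pi^+,\pi^-)}$. The sum runs
over all $2k$-tuples of signings, and $\pi^+,\pi^-$ are the average cut
vectors of the two halves. We use Maurey's empirical method. Replacing
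arbitrary $\pi^\pm$ by averages of $k$ independent samples preserves the
linear terms in expectation. It changes each $\pi_e^+-\pi_e^-$ by at most
$k^{-1/2}$ in mean absolute value. Hence
\[
 D_2(y)\le\Psi(y)+\omega HW/\sqrt k\le\Psi(y)+\eps^{13/12}H\nu.
\]
In the other direction, $J_2=J_1-\langle b,\pi^++\pi^-\rangle$ and
$\beta b_0/k\ge4\log(1/\eps)$. Thus
\begin{align*}
 \Psi(y)-D_1(y)
 &\le\frac{2k}\beta\log\sum_\sigma e^{-\beta b[\sigma]/k}\\
 &\le\frac{2k}\beta\log\bigl(2^r(1+\eps^4)^{2|E|}\bigr)
 \le C\eps^{13/12}H\nu.
\end{align*}

\paragraph{Replacement.}
The third derivative of $\Psi$ in any coordinate is at most $C\beta^2$ in
absolute value. Lindeberg's replacement argument~\cite{chatterjee} and
\eqref{eq:noise} give
\[
 |\E\Psi(\delta)-\E\Psi(\delta^G)|
 \le C\beta^2\cdot\frac{\eps^2H}\eta\cdot\frac{\eps^2H^2W}\eta
 \le C\eta^{-2}\eps^{14/12}H\nu.
\]
Adding the estimates proves the lemma.
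\end{proof}

\begin{proposition}[One piece]\label{prop:piece}
Every piece admits vectors $x\ge0$ and $0\le y\le w$ on $E$ such that
\[
 |\supp x|\le\frac{2\Ps^2r+C\eta\nu+C\ell/\eta}{\eps^2},\qquad
 \sum_e\frac{y_e}{h_e}=o(\nu),
\]
and $|(x+y-w)[\sigma]|\le((1+\eta)\eps w+2b)[\sigma]$ for all $\sigma$.
\end{proposition}
\begin{proof}
Since $(1+\eta)^{-1}+\eta/4<1$, Markov's inequality gives an outcome with
$\sum_e\xi_e\le(1+\eta)\sum_ep_e$ and
$D\le C\eta^{-3}\eps^{13/12}H\nu$. Apply \cref{lem:repair} to
$\delta-\rho$ with $c=\eps w+2b$ and $\lambda=\eta\eps$. Define
\[
 x_e=\theta_e(1-\omega)w_e\xi_e/p_e,\qquad
 y_e=(1-\theta_e)w_e+\theta_e(\omega w_e-\rho_e).
\]
Then $x+y-w=\theta\odot(\delta-\rho)$, which gives the cut inequality.
\Cref{lem:count} bounds the support of $x$. Since
$|\rho_e|\le\omega w_e$, we have $0\le y\le w$ and
\[
 \sum_e\frac{y_e}{h_e}\le2\omega W+\frac\Lambda H\cdot\frac{2D}{\eta\eps}
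 \le2\omega\nu+C\eta^{-4}\eps^{1/24}\nu=o(\nu).\qedhere
\]
\end{proof}

\section{The complete construction}

We first prepare the graph so that the remainders $y$ have small total
leverage. We then read the scales from a maximum spanning forest, in the
spirit of the edge strengths of~\cite{bk}.

\begin{lemma}[Removing dominant weights]\label{lem:trim}
Let $k\ge3$ be an integer. For any weights $w^0\ge0$ there are weights
$0\le w\le w^0$ that differ from $w^0$ on at most $2kn$ edges and have
the following property. If $d_v$ and $R_e$ are the degrees and
resistances of $w$, then every $0\le y\le w$ satisfies
\[
 \sum_{e\in\supp w}y_eR_e
 \le\sum_{uv\in\supp w}y_{uv}\Bigl(\frac1{d_u}+\frac1{d_v}\Bigr)+\frac{2n}k.
\]
\end{lemma}
\begin{proof}
Maximize $\sum_ew_e$ subject to $0\le w\le w^0$ and
$w_{uv}\le\max\{d_u,d_v\}/k$. If $w_{uv}<w^0_{uv}$, the last constraint
is tight. Each vertex meets at most $k$ tight edges of positive weight.
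The other tight edges join vertices of degree zero. The edges of
$\supp w^0$ among those vertices contain no subgraph of minimum degree
$k$, since we could give such a subgraph a small uniform weight. So there
are at most $kn$ of them.

For $e=uv\in\supp w$, put $l_e=1/d_u+1/d_v$. The test vector
$e_u/d_u-e_v/d_v$ gives
\[
 R_e\ge\frac{l_e^2}{l_e+2w_e/(d_ud_v)}\ge(1-2/k)\,l_e.
\]
If $n'$ vertices have positive degree, then $\sum_ew_el_e=n'$, and
Foster's theorem gives $\sum_ew_eR_e\le n'$. The nonnegative numbers
$R_e-(1-2/k)l_e$ therefore have $w$-weighted sum at most $2n/k$.
\end{proof}

\begin{lemma}[Forest scales]\label{lem:forest}
For any $w\ge0$ there is a forest $F$ with the same components as
$\supp w$, and with weights $\bar w$ satisfying
$\bar w[\sigma]\le\frac32w[\sigma]$, such that the following holds. Let
$h_{uv}$ be the smallest weight on the path from $u$ to $v$ in $F$. Then
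\[
 \sum_{e\in\supp w}\frac{w_e}{h_e}\le Cn,\qquad
 \frac1{d_u}+\frac1{d_v}\le\frac3{h_{uv}}
 \quad\text{for }uv\in\supp w.
\]
\end{lemma}
\begin{proof}
By \cref{thm:cnw}, $w$ has a $\frac12$-cut sparsifier $w'$ with at most
$Cn$ edges. Let $F$ be a maximum spanning forest of $w'$, with the
weights of $w'$. The singleton cuts give
$h_{uv}\le\frac32\min\{d_u,d_v\}$. For $h>0$, the edges with $h_e<h$ are
those joining different components of $\{f:w'_f\ge h\}$. Summing the cut
inequality over these components gives
$\sum_{h_e<h}w_e\le2\sum_{w'_f<h}w'_f$. Integrate against $h^{-2}dh$ to
obtain $\sum_ew_e/h_e\le2|\supp w'|$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
If $n\le1/\eps$, the input has at most $n/\eps$ edges and we keep it.
Otherwise, use \cref{thm:cnw} to pass to an $\eta\eps$-cut sparsifier
with at most $n/\eps^3$ edges. Apply \cref{lem:trim} to it with
$k=\lceil1/\eps\rceil$. We keep the removed weight exactly, at a cost of
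$O(n/\eps)$ edges. It remains to sparsify the resulting weights $w$. Take
$F$ and $h$ from \cref{lem:forest}.

\paragraph{Forming the pieces.}
Consider the thresholds $T=Q^j$, where $j$ ranges over one residue class
modulo $N$. Consecutive thresholds differ by a factor $\Lambda$. Let
$E_0$ consist of the edges with $h_e\in[T/Q,T)$ for some threshold $T$.
Choose the residue class so that
$\sum_{e\in E_0}w_e/h_e\le Cn/N$. The other edges split into the sets
\[
 E_T=\{e:\ T/\Lambda\le h_e<T/Q\}.
\]
Each nonempty $E_T$ gives a piece of height $T/Q$ on its endpoints. The
clusters are induced by the components of $\{f\in F:\bar w_f\ge T\}$, and
the blocks by those of $\{f\in F:\bar w_f\ge T/\Lambda\}$. Order each
cluster by a depth-first traversal of its tree. The tree paths between
consecutive vertices use each forest edge at most twice. Since the path
edges of this piece have weight $\eta\eps T/2$,
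\begin{equation}\label{eq:helper}
 \sum_Tb^T[\sigma]
 \le\eta\eps\sum_{f\in F}\chi^\sigma_f\sum_{T\le\bar w_f}T
 \le2\eta\eps\,\bar w[\sigma]\le3\eta\eps\,w[\sigma].
\end{equation}

\paragraph{Summing the parameters.}
The number $r_T$ is at most the number of forest edges with weight in
$[T/\Lambda,T)$. Hence $\sum_Tr_T\le n$ and $\sum_T\nu_T\le Cn$, however
many pieces share a vertex. To bound $\sum_T\ell_T$, give each component
$A$ of $\{f\in F:\bar w_f\ge T\}$ the value $(\sqrt\eps|A|-1)_+$. The
total value lies in $[0,\sqrt\eps\,n]$. It increases by at least $\ell_T$
when $T$ drops to $T/\Lambda$. Thus $\sum_T\ell_T\le\sqrt\eps\,n$.

Apply \cref{prop:piece} to every piece. Let $x=\sum_Tx^T$, and let $y$
equal $y^T$ on $E_T$ and $w$ on $E_0$. By \eqref{eq:helper},
\[
 |\supp x|\le(2\Ps^2+C\eta)\frac n{\eps^2},\qquad
 |(x+y-w)[\sigma]|\le(1+7\eta)\eps\,w[\sigma].
\]

\paragraph{The remainder.}
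We have $0\le y\le w$ and $\sum_ey_e/h_e\le Cn/N+o(n)$.
\Cref{lem:trim,lem:forest} give $\sum_ey_eR_e\le C\eta^3n$, and
$\eta^3n\ge1$. By \cref{thm:cnw} with $\delta=\eta\eps$, we can replace
$y$ by a nonnegative vector on at most $C\eta n/\eps^2$ edges, with
additional error $\eta\eps\,w[\sigma]$.

Altogether we obtain a $(1+C\eta)\eps$-cut sparsifier of the input with
at most $(2\Ps^2+C\eta)n/\eps^2$ edges. Rescaling $\eps$ and $\eta$
proves the theorem.
\end{proof}

\section{The matching lower bound}

We find two random cuts that have almost the same expected weight in the
input but different expected weights in any sparse reweighting. The
construction uses the following result.

\begin{theorem}[The optimal martingale]\label{thm:martingale}
There is a process $(U_t)_{0\le t<1}$, progressively measurable for a
standard Brownian motion $B$, such that
\[
 \E U_t^2=1\ \text{ for a.e. }t,\qquad
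 \Bigl|\int_0^1U_t\,dB_t\Bigr|\le1\ \text{ a.s.},\qquad
 \int_0^1\E U_t\,dt=\Ps.
\]
\end{theorem}

El Alaoui, Montanari, and Sellke~\cite{ems,ems-local} obtain this
assuming that the minimizer $\zeta_*$ in \eqref{eq:parisi} is strictly
increasing on $[0,1)$. They take $U_t=\partial_x^2\Phi_{\zeta_*}(t,X_t)$,
where $dX_t=\zeta_*(t)\partial_x\Phi_{\zeta_*}(t,X_t)\,dt+dB_t$ and
$X_0=0$. The assumption is proved in the preprint~\cite{openai}; see
also~\cite{chen}.

\begin{lemma}[Correlated signs on weighted trees]\label{lem:local}
For every $\eta>0$ there are $k\ge1$ and $\eps_1>0$ with the following
property. Let $x$ be the edge weights of a graph of girth greater than
$2k+1$. Suppose all weights are at most $\eps_1$ and all weighted degrees
lie in $[1-\eps_1,1+\eps_1]$. Then there are random signings
$\sigma^+,\sigma^-$ such that
\[
 \pm\E\sigma^\pm_u\sigma^\pm_v\ge(2\Ps-\eta)\sqrt{x_{uv}}
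 \quad\text{on every edge},
\]
and $\E\sigma_u^\pm\sigma_v^\pm=0$ whenever $u,v$ are at distance greater
than $2k$.
\end{lemma}
\begin{proof}
Let $Z^0$ be a uniform sign, and let $Z^1,\ldots,Z^k$ be independent
standard Gaussians, independent of $Z^0$. Approximate the process in
\cref{thm:martingale} in $L^2$ by a simple process on a uniform grid, and
normalize each step. For some $k\ge1/\eta$, this gives bounded continuous
functions $U_j(z^1,\ldots,z^{j-1})$ with $\E U_j^2=1$ and
$k^{-1}\sum_j\E U_j\ge\Ps-\eta$. We may also require that
$f_0=k^{-1/2}\sum_jU_jZ^j$ be within $\eta$ in $L^2$ of a variable with
values in $[-1,1]$. Clipping and smoothing give a function $f$ with
values in $[-1,1]$, bounded first and second derivatives, and
$\|f-f_0\|_2\le2\eta$.

Replace $U_j(z)$ by $U_j(z^0z)$ and $f(z)$ by $z^0f(z^0z)$. Define
$A_0=z^0$ and $A_j=U_jz^j$. The functions $f$ and $A_j$ are now odd under
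a simultaneous change of sign of $(z^0,\ldots,z^k)$. The $A_j(Z)$ are
orthonormal, and $f_0=k^{-1/2}\sum_{j\ge1}A_j$. Put
\[
 \vartheta=\sum_{j=0}^{k-1}\E[fA_j]\,\E[fZ^{j+1}].
\]
With $f_0$ in place of $f$, this sum equals $k^{-1}\sum_{j=2}^k\E U_j$.
Bessel's inequality for the families $(A_j)$ and $(Z^j)$ therefore gives
$\vartheta\ge\Ps-6\eta$.

Give each vertex an independent uniform sign $z_v^0$. For a fixed choice
of $\pm$, define messages on directed edges by $z^0_{v\to u}=z_v^0$ and
\[
 z^{j+1}_{v\to u}=\pm\sum_{u'\sim v,\ u'\ne u}
 \sqrt{x_{vu'}}\,A_j(z_{u'\to v}),\qquad0\le j<k.
\]
Define $z_v$ by the same formula, summing over all neighbors. Given the
messages, draw the signs $\sigma_v^\pm$ independently with means
$f(z_v)$. Each sign has mean zero by oddness, and depends only on
randomness within distance $k$. This proves the last assertion.

By the girth assumption, the terms in each sum are independent. They are
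centered by oddness. We claim that every message and every $z_v$ has
bounded fourth moments and converges in law to $Z$, uniformly as
$\eps_1\to0$. If this holds through coordinate $j$, then the covariance
matrix of $(A_0,\ldots,A_j)(z_{u'\to v})$ tends to the identity, and its
fourth moments are bounded. The weights are small and their sum tends to
one. Lyapunov's central limit theorem and the fourth-moment bound for
independent sums give the claim through coordinate $j+1$.

For an edge $uv$, the messages $z_{u\to v}$ and $z_{v\to u}$ are
independent, and
$z_v^{j+1}=z_{v\to u}^{j+1}\pm\sqrt{x_{uv}}A_j(z_{u\to v})$. Expand
$f(z_u)f(z_v)$ to first order. The constant term has mean zero, and the
remainder has mean $O(x_{uv})$. Thus
\[
 \E\sigma_u^\pm\sigma_v^\pm
 =\pm2\sqrt{x_{uv}}\Bigl(\sum_{j=0}^{k-1}\E[fA_j]\,\E[\partial_{j+1}f]+o(1)\Bigr)
 =\pm2\sqrt{x_{uv}}\,(\vartheta+o(1)),
\]
by Gaussian integration by parts. Rescale $\eta$ to finish.
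\end{proof}

\begin{proof}[Proof of \cref{thm:lower}]
Take $k$ from \cref{lem:local}, and let $D=\lceil\eps^{-4}\rceil$. There
are arbitrarily large $D$-regular graphs of girth greater than
$2k+1$~\cite{es}. Choose one, and scale its weights to $w_e=1/D$. Let $x$
be an $\eps$-cut sparsifier with $m$ edges. We may assume
$m\le2n/\eps^2$.

The singleton cuts show that the degrees of $x$ lie in
$[1-\eps,1+\eps]$. The cuts of adjacent pairs then give
$x_e\le2\eps+1/D\le3\eps$. So \cref{lem:local} applies to $x$ for small
$\eps$. If an input edge is missing from $\supp x$, its endpoints are at
distance greater than $2k$ in $\supp x$. Hence
$|\E w[\sigma^\pm]-n/4|\le m/(2D)$. The cut guarantee now gives
\[
 (2\Ps-\eta)\sum_ex_e^{3/2}
 \le\E x[\sigma^-]-\E x[\sigma^+]
 \le\frac{\eps n}2+\frac mD
 \le(1+4\eps)\frac{\eps n}2.
\]
By convexity, $\sum_ex_e^{3/2}\ge((1-\eps)n/2)^{3/2}/\sqrt m$. Therefore
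\[
 m\ge\frac{(2\Ps-\eta)^2(1-\eps)^3}{2(1+4\eps)^2}\cdot\frac n{\eps^2},
\]
and rescaling $\eta$ proves the theorem.
\end{proof}

\section{Conclusion and future work}

The worst-case size of a cut sparsifier is $(2\Ps^2+o(1))n/\eps^2$. The
main step conditions Gaussian noise on its ground state. This identifies
both the sampling probabilities and the radius of the small-ball
estimate with the gradient of one convex function.

The most immediate question is algorithmic. Our proof uses that gradient
and two exponentially large linear programs, and we do not know whether
the same constant can be reached in polynomial time. We have also made
no attempt to optimize the lower-order term. Finally, our hard instances
have large girth. \Cref{thm:lower} does not address the clique, where a
sparsifier may contain short cycles.

\section*{AI disclosure}

This paper, including its proofs, was written by an AI system. It has not
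been independently refereed.

\end{document}
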